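\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb C)}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{dd}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Universality of CLE(4) for reflection positive loop models]{Tau-functions without free fermions: universality of CLE(4) for reflection positive loop models}
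\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider models of non-crossing loops on the square lattice with weight $2$ per loop. The local weights are symmetric and otherwise subject to one open condition: a certain finite matrix is positive definite. This class contains the double-dimer model, its interacting versions, the critical FK model with $q=4$, and an open set of square-lattice O(2) models. We prove that such a model has only two possible scaling limits in the plane. In almost every phase, the probabilities of cylindrical events converge either to those of the empty ensemble or to those of the nested CLE(4). The stiffness of the height function equals $0$ or $2/\pi$ accordingly.

No exact solvability, FKG inequality or crossing estimate is assumed. Reflection positivity and gauge invariance force the topological correlators to converge to a power of the isomonodromic tau-function. We then show that the only powers having an expansion in the lamination basis with non-negative, super-exponentially decaying coefficients are the zeroth and the first.
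\end{abstract}

\maketitle

\section{Introduction and main results}

The conformal loop ensemble CLE(4) is expected to describe critical planar models of disjoint loops of weight two, whatever their local weights are. The best studied example is the double-dimer model. Kenyon \cite{Ken} introduced its topological correlators and Dub\'edat \cite{Dub} identified their limit with an isomonodromic tau-function. Basok and Chelkak \cite{BC} recovered the probabilities of cylindrical events from these correlators, and an estimate of Bai and Wan \cite{BW} completed the identification with CLE(4). Convergence as curves has since been proved in the half-plane \cite{OAI1} and in other settings, e.g.\ in \cite{Li}. A second example, the critical FK model with $q=4$ on $\Z^2$, was recently treated by Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM}.

These results use special features of the two models. Double-dimers are determinantal, and the FK model is both integrable and positively associated. A generic change of the local weights destroys exact solvability, and positive association may fail as well. The goal of this paper is to show that the scaling limit does not depend on these features: within an open class of weights, \emph{CLE(4) is the only non-trivial limit}.

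Fix a finite set of labels. Each label prescribes a number, possibly zero, of equally spaced marked points on a unit segment. A \emph{tile} is a unit square with labelled sides, together with a non-crossing pairing of its marked points by arcs. A \emph{tile model} assigns a weight $\mathrm{wt}\ge0$ to each tile, invariantly under the eight symmetries of the square.

For even $N$, fill the torus $(\R/N\Z)^2$ with tiles so that the labels match. The arcs form disjoint loops. We include in the configuration a \emph{shading} of their complement by signs $\pm$ that change across each loop; in particular, we require such a shading to exist. The measure $\PP_N$ is proportional to
\[
2^{\#\mathrm{loops}}\prod\nolimits_{\text{tiles}}\mathrm{wt}.
\]
Orient the loops by independent fair coins. The \emph{height function} $h$, defined locally up to a constant, jumps by one across each loop and is larger on its left.

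An oriented state of a side consists of its label and of an arrow across the side at each marked point. Let $\xi$ be the oriented state of the left and bottom sides of a square, and $\xi'$ that of the top and right sides. We identify the two sets of states by reflecting the labels and the heights in the diagonal that separates them. The \emph{gate} $B(\xi,\xi')$ is the total weight of the tiles that have these labels and whose arcs are consistent with these arrows. It is a symmetric matrix.

\begin{defin}
A tile model is called \emph{positive} if its gate is positive definite.
\end{defin}

For any set of labels, the positive models form a relatively open convex cone in the set of all weights.

\begin{ex}\label{ex}
(i) The O(2) model of Bl\"ote and Nienhuis \cite{BN} has at most one marked point per side. Its weights are $1$ for the empty tile, $u$ for one turn, $v$ for a straight arc, and $w$ for each tile with two turns. The gate consists of the blocks
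\[
\begin{pmatrix}w\end{pmatrix},\qquad \begin{pmatrix}u&v\\v&u\end{pmatrix},\qquad \begin{pmatrix}1&u&u\\u&2w&w\\u&w&2w\end{pmatrix}.
\]
Hence the model is positive exactly when $u>v$ and $3w>2u^2$. For $w>\frac12$ its height function violates the FKG lattice condition.

(ii) Keeping only the label with one marked point gives the loops of the critical FK model with $q=4$. This model is positive.

(iii) The midpoints of the sides form a square lattice having four edges in each tile. Two independent dimer covers of this lattice define a positive tile model, see Section~\ref{sub:dd}. It stays positive if we give an arbitrary weight $x>0$ to each vertex whose two dimers lie in different tiles. These interacting double-dimers connect Kenyon's model ($x=1$) with (ii) ($x\to\infty$).
\end{ex}

Let $\PP$ be any subsequential limit of $\PP_N$. A \emph{phase} is a conditional law of $\PP$ given the events invariant under $2\Z^2$. If infinite strands appear in the limit, we join them as they were joined on the torus; they turn out not to cross at infinity. Section~\ref{sub:ins} gives the details.

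Let $\lambda_1,\dots,\lambda_n\in\C$, $n\ge4$, be distinct punctures and let $\Sigma=\C\mathrm P^1\setminus\{\lambda_1,\dots,\lambda_n\}$. A \emph{lamination} is an isotopy class of finitely many disjoint simple loops in $\Sigma$. It is \emph{macroscopic} if each loop has at least two punctures on either side. Its \emph{complexity} $|\Gamma|$ is its intersection number with a fixed ideal triangulation. For a loop ensemble $\Theta$ we write $\Theta\sim\Gamma$ if $\Gamma$ is what remains after erasing the loops having at most one puncture on one of their sides. As in \cite{BC}, these events are called \emph{cylindrical}.

We denote by $\Theta^\delta$ the loops of a phase rescaled by $\delta$; in this case the punctures are moved to the nearest points of $2\delta\Z^2$. We denote by $\Theta^\star$ the nested CLE(4) in the whole plane \cite{KW,MWW}. For a representation $\rho:\pi_1(\Sigma)\to\SL$ with unipotent local monodromies, the \emph{topological correlator} is
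\begin{equation}\label{eq:tau}
\tau^\delta(\rho):=\E\prod_{\gamma\in\Theta^\delta}\tfrac12\Tr\rho(\gamma)=\sum_{\Gamma\text{ macroscopic}}2^{-\#\mathrm{loops}(\Gamma)}\,\PP[\Theta^\delta\sim\Gamma]\,f_\Gamma(\rho),
\end{equation}
where $f_\Gamma(\rho):=\prod_{\gamma\in\Gamma}\Tr\rho(\gamma)$. We use the following known result about its half-plane counterpart.

\begin{theorem}[{\cite{Dub}, \cite[Theorem 1.3 and Corollary 1.7]{BC}, \cite{BW}}]\label{thm:known}
The topological correlators of double-dimers in the upper half-plane converge to a function $\tau_{\mathbb H}(\lambda;\rho)$. As a function of $\lambda$, it is the Jimbo--Miwa--Ueno tau-function of the punctures together with their mirror images. As a function of the locally unipotent representation $\rho$, it is the sum of the lamination series of the nested CLE(4) in $\mathbb H$, which converges locally uniformly.
\end{theorem}

Our main result is the following dichotomy.

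\begin{theorem}\label{thm:main}
Consider a positive tile model and a subsequential limit $\PP$. For almost every phase there exists $k\in\{0,1\}$ such that the following holds.

\noindent (i) One has $\Var(h(x)-h(0))=(2k/\pi^2+o(1))\log|x|$ as $x\to\infty$. Tested against smooth compactly supported functions of mean zero, $h(\cdot/\delta)$ converges in law to the Gaussian field with covariance $(2k/\pi)(-\Delta)^{-1}$.

\noindent (ii) Let $\Theta=\Theta^\star$ if $k=1$ and $\Theta=\varnothing$ if $k=0$. For all punctures and all $R>0$,
\[
\sup\nolimits_{\Gamma}\,R^{|\Gamma|}\,\bigl|\,\PP[\Theta^\delta\sim\Gamma]-\PP[\Theta\sim\Gamma]\,\bigr|\ \to\ 0\qquad\text{as }\delta\to0 .
\]
\end{theorem}

Thus a qualitative sign of criticality already implies conformal invariance.

\begin{cor}
In almost every phase of a positive tile model, the following are equivalent.

\noindent (a) $\limsup_{x\to\infty}\Var(h(x)-h(0))/\log|x|>0$.

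\noindent (b) For some four punctures, the probability that a loop of $\Theta^\delta$ separates two of them from the other two does not tend to zero.

\noindent (c) The probabilities of all cylindrical events converge to those of CLE(4).
\end{cor}

\begin{proof}
Each statement holds if $k=1$ and fails if $k=0$.
\end{proof}

\begin{rem}
The theorem does \emph{not} decide which alternative holds for given weights. For instance, we expect $k=1$ in Example~\ref{ex}(iii) for all $x\ge1$, but we do not prove this. The convergence is that of cylindrical events in the whole plane. We claim neither convergence as curves nor results in domains with boundary.
\end{rem}

Several ideas used below come from earlier work. The prediction that a critical model with SU(2) symmetry has a current algebra of quantized level is due to Affleck \cite{Aff} and Affleck--Haldane \cite{AH}. The principle that a free two-point function determines all correlations goes back to Jost and Schroer and to \cite{FJ}. Reflection positivity was used to obtain Gaussian limits of particular height functions in \cite{DKLM} and \cite{OAI2}, and the spectral argument of Section~\ref{sub:two} is in the spirit of these works. We also use chessboard estimates \cite{FILS}, the complex gauge transformations of McBryan and Spencer \cite{MS}, and the coefficient bound of \cite{BC}.

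\section{Toy example $n=4$ and the strategy of the proof}

This section is informal. Suppose we know that $\tau^\delta\to(\tau^\star)^k$, where $\tau^\star$ is the correlator of $\Theta^\star$ and $k>0$ is an unknown real number. Take four punctures with cross-ratio $e^{-L}$, where $L$ is large. Let $2\cos\pi\alpha$ be the trace of $\rho$ along the core of the long annulus separating the two pairs. Only laminations crossing this annulus feel a Dehn twist along the core. The asymptotics of the tau-function shows that the twist changes $(\tau^\star)^k$ by about
\[
\exp\bigl(-L(\tfrac12k\alpha^2+1-\alpha)\bigr),\qquad 0<\re\alpha<1.
\]
If $k<1$, this exponent and its image under $\alpha\mapsto2-\alpha$ violate the maximum principle along the line $\re\alpha=1$. If $k>1$, the exponent is smallest at the interior point $\alpha=1/k$. But $\alpha$ is a Fourier variable dual to the winding of the crossing strands, and the Fourier transform of a positive measure is largest where all phases agree. This happens at $\alpha=0$ or at $\alpha=1$. Hence $k=1$, and one recovers the two-arm exponent $\frac12$ of CLE(4).

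To reach this point we replace flat connections by arbitrary smooth connections $A$ and study $Z_\delta(A)=\E\prod_\gamma\frac12\Tr\mathrm{hol}(A,\gamma)$. The argument has three steps.

-- Positivity of the gate gives reflection positivity in the diagonal directions and the bound $|Z_\delta(A)|\le\exp(C\|A\|^2_{L^2})$. This bound replaces crossing estimates. The four mirror directions force the covariance of $h$ to be asymptotically $k$ times that of double-dimers. This is done in Section~\ref{sec:rp}.

-- Connections with unipotent singularities are not in $L^2$, but a complex gauge transformation makes the singularities harmless. Hence $\tau^\delta$ is bounded uniformly in $\delta$, and its limit is determined by smooth connections. This is done in Section~\ref{sec:top}.

-- The Taylor coefficients of a limit $Z$ of $Z_\delta$ are harmonic forms with controlled poles. A Liouville argument gives $Z=(Z_\dd)^k$, where $Z_\dd$ is the limit for double-dimers. This is done in Section~\ref{sec:cur}.

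Section~\ref{sec:main} makes the toy computation rigorous and proves Theorem~\ref{thm:main}.

\section{Reflection positivity and Gaussian domination}\label{sec:rp}

\subsection{Insertions and phases}\label{sub:ins}
For a lattice box $Q$ in the torus, the parts of the loops lying outside $Q$ pair the marked points of $\partial Q$. We record these \emph{outer pairings}, for all boxes, as part of the configuration. The limit $\PP$ is taken in the resulting compact product space. Thus it makes sense under $\PP$ to say that two arcs belong to the same loop.

Give each loop the reference orientation that has the sign $+$ on its left. Colour it $1$ if its random orientation is the reference one, and $2$ otherwise. Reflections carry the shading and the colours along, so they send $h$ to its mirror image. Phases are the conditional laws given the $\sigma$-algebra $\mathcal I$ of $2\Z^2$-invariant events determined by the shaded coloured tiles.

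In terms of the colours of the marked points, the weight on the torus is a product over squares. Each factor is $\mathrm{wt}$ times the indicator that the colours agree at the two ends of each arc. An \emph{insertion} $F$ on a finite set of squares is a complex function that replaces the product of these indicators over the set. It may depend on the tiles, the shading and the colours of the marked points in these squares. Let $\langle F\rangle_N$ be the modified partition function divided by the original one.

Equivalently, $\langle F\rangle_N=\E_N\widetilde F$, where $\widetilde F=2^{-\ell}\sum F$. Here $\ell$ is the number of loops visiting the set, and the sum is over the colourings that are constant along the parts of the loops outside it. The function $\widetilde F$ is determined by the configuration in a box and its outer pairing. So the formula $\langle F\rangle=\E\widetilde F$ makes sense for $\PP$ and for its phases. For insertions on disjoint sets,
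\begin{equation}\label{eq:factor}
\widetilde{FG}=\widetilde F\,\widetilde G\quad\text{unless some loop visits both sets.}
\end{equation}
A local function of the coloured configuration, multiplied by the indicators, is an insertion. We call such insertions \emph{classical}.

For a mirror line, let $\theta F$ be the reflected and complex conjugated insertion. \emph{Reflection positivity} means that $\|F\|^2:=\langle F\,\theta F\rangle\ge0$ for $F$ lying on one side of the mirror. It implies $|\langle F\,\theta G\rangle|\le\|F\|\,\|G\|$.

On the torus this holds for all insertions and all pairs of opposite horizontal or vertical lattice lines. Indeed, once the data on the two lines are fixed, the two halves give conjugate sums. Hence the chessboard estimate \cite{FILS} applies to insertions $F_t$ on distinct single squares:
\begin{equation}\label{eq:chess}
\Bigl|\Bigl\langle\prod\nolimits_tF_t\Bigr\rangle\Bigr|\le\prod\nolimits_t z(F_t),\qquad z(F):=\limsup_{N\to\infty}\Bigl\langle\prod\nolimits_{t'}\theta_{t'}F\Bigr\rangle_N^{1/N^2}.
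\end{equation}
Here $\theta_{t'}F$ is the copy of $F$ brought to the square $t'$ by successive reflections, and $t'$ runs over the whole torus. By the same estimate, $z$ is a seminorm. The formula for $\widetilde F$ gives $z(F)\le C\max|F|$.

A vertex $(x,y)\in\Z^2$ is even or odd according to the parity of $x+y$. Each square has an even and an odd diagonal; orient the odd one arbitrarily. For $g\in\SL$ define the one-square insertion $W_g$ as the product, over the arcs, of the entries $(g^{\epsilon})_{cc'}$. Here $c$ and $c'$ are the colours at the beginning and at the end of the arc in its reference orientation. The exponent $\epsilon$ is $1$ or $-1$ if the arc crosses the even diagonal in the direction of the odd one or against it, and $0$ if it does not cross. For a finitely supported family $\mathbf g=(g_t)$ put $W_{\mathbf g}=\prod_tW_{g_t}$. Then
\[
\widetilde W_{\mathbf g}=\prod\nolimits_\gamma\tfrac12\Tr\mathrm{hol}(\mathbf g,\gamma).
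\]
A horizontal or vertical reflection replaces $g$ by $(g^*)^{\pm1}$. If $\sigma=\mathrm{diag}(1,-1)$, then $W_{\exp(s\sigma)}$ is the classical insertion $e^{sD}$, where $D$ is the increment of $h$ along the even diagonal.

The goal of the next two subsections is the following statement.

\begin{prop}\label{prop:phase}
Almost every phase of a positive model is invariant under $2\Z^2$ and under the four lattice reflections fixing the origin. Its coloured tiling is ergodic, and $\langle G\rangle=\E G$ for classical $G$. Moreover:

\noindent (P1) reflection positivity in the two axes holds for all insertions;

\noindent (P2) reflection positivity in the two diagonals holds for classical insertions;

\noindent (P3) $|\langle W_{\mathbf g}\rangle|\le\exp\bigl(C\sum_t d(g_t)^2\bigr)$, where $d(g):=\log(1+\|g-\Id\|)$;

\noindent (P4) almost surely, all outer pairings are non-crossing.
\end{prop}

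\subsection{Consequences of the positivity of the gate}

\begin{lemma}\label{lem:gate}
(i) Let $D_t$ be the increment of $h$ along the diagonal of the square $t$ in the direction $(1,1)$. For $|s|\le1$, any set of squares and any signs,
\[
\E_N\exp\Bigl(s\sum\nolimits_t\pm D_t\Bigr)\le\exp\bigl(Cs^2N^2+o(N^2)\bigr).
\]
\noindent (ii) The measure $\PP$ satisfies (P2).
\end{lemma}

\begin{proof}
Slice the torus into $N$ layers, each being a closed anti-diagonal of $N$ squares. The partition function is $\mathcal Z_N=\Tr(B_1\cdots B_N\Pi)$. Here $B_j$ is the product of the commuting gates of the $j$th layer, acting on shaded oriented states of a staircase, and $\Pi$ is a cyclic shift. The norm $\beta_N=\|B_j^{1/2}B_{j+1}^{1/2}\|$ does not depend on $j$. We first show that
\begin{equation}\label{eq:pressure}
\beta_N^N\le e^{o(N^2)}\mathcal Z_N .
\end{equation}

Let $\mathcal Z_L^{\rm free}$ be the partition function of the coloured model in an $L\times L$ box, summed over all boundary data. By submultiplicativity, $L^{-2}\log\mathcal Z_L^{\rm free}$ has a limit $P$. We have $\beta_N^N\le\Tr(B_1B_2)^{N/2}$, and this trace is the partition function of another torus made of $N^2$ squares. Cutting that torus into large boxes bounds it by $e^{PN^2+o(N^2)}$.

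On the other hand, the row transfer matrices $T$ of the coloured model are symmetric and have dimension at most $C^N$. So $\langle\mathbf1,T^N\mathbf1\rangle\le C^N\Tr T^N$. Applying this in both directions gives $\mathcal Z_N^{\rm free}\le C^{2N}\mathcal Z_N$, and \eqref{eq:pressure} follows. Consequently, if each $B_j$ is replaced by $B_j^{1/2}U_jB_j^{1/2}$, the new trace is at most
\begin{equation}\label{eq:U}
e^{o(N^2)}\,\mathcal Z_N\prod\nolimits_j\|U_j\| .
\end{equation}

(i) We have $D_t=q(\xi')-q(\xi)$, where $q$ is the height of the middle corner of the two sides relative to the top left corner. The tilted gate is $e^{-sq}Be^{sq}=B^{1/2}UB^{1/2}$, with
\[
U=\Id+s\,(B^{1/2}qB^{-1/2}-B^{-1/2}qB^{1/2})+O(s^2).
\]
The linear term is antisymmetric, so $\|U\|\le1+Cs^2$. Now apply \eqref{eq:U}.

(ii) Let the mirror pass through the layer $0$, and let $G$ be a real local function of the layers $1,\dots,r$. The gates are invertible. Hence inserting $G$ replaces $B_0^{1/2}B_1\cdots B_r$ by $OB_0^{1/2}B_1\cdots B_r$ for some operator $O$. It acts on a bounded part of the staircase, because all but boundedly many gates cancel with their inverses. Therefore inserting $1-\varepsilon\,G\,\theta G$ amounts to taking $U_0=\Id-\varepsilon O^*O$. For small $\varepsilon>0$ the function is positive and the operator is a contraction.

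Insert $cN^2$ well separated translates of this function. By Jensen's inequality and \eqref{eq:U},
\[
cN^2\,\E_N\log(1-\varepsilon\,G\,\theta G)\le o(N^2).
\]
Letting $N\to\infty$ and then $\varepsilon\to0$ gives $\E[G\,\theta G]\ge0$. The other diagonal is symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:phase}}
\emph{Step 1: (P3) for $\PP$.} By \eqref{eq:chess} it suffices to prove $z(W_g)\le e^{Cd(g)^2}$. Away from the identity this follows from $z(F)\le C\max|F|$. So let $g=e^a$ with $a$ small.

If $a$ is anti-Hermitian, all holonomies in \eqref{eq:chess} are unitary, and $z(W_g)\le1$. If $a$ is Hermitian, a global unitary conjugation reduces to $a=s\sigma$. The product in \eqref{eq:chess} is then the exponential of $s$ times a signed sum of increments along even diagonals. We separate the two directions of these diagonals by the Cauchy--Schwarz inequality and apply Lemma~\ref{lem:gate}(i). This gives $z(W_g)\le1+C|a|^2$.

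In general, write $a=a'+a''$ as a sum of matrices of these two kinds. Since $W_{\exp a}$ is a smooth function of $a$,
\[
W_{\exp a}=\tfrac12W_{\exp2a'}+\tfrac12W_{\exp2a''}+O(|a|^2).
\]
The bound follows because $z$ is a seminorm.

\emph{Step 2: decay of connections.} We claim that for marked points $x,x'$ at a large distance $r$,
\begin{equation}\label{eq:conn}
\PP[\,x\text{ and }x'\text{ lie on the same loop}\,]\le Cr^{-c}.
\end{equation}
Let $\varphi$ be a finitely supported real function on odd vertices. Take $g_t=\exp(\nabla_t\varphi\cdot\sigma)$, where $\nabla_t\varphi$ is the increment along the odd diagonal. In addition, insert the matrix units $E_{12}$ at $x$ and $E_{21}$ at $x'$. The resulting product of half-traces is
\[
\tfrac12e^{\pm2(\varphi(x)-\varphi(x'))}\,\mathbf1[\text{same loop}],
\]
where the sign is fixed and $\varphi$ is evaluated at the odd endpoints of the sides containing $x$ and $x'$. Choose $\varphi=\pm\beta\log_+(r/(1+|\cdot-x|))$ with this sign. By \eqref{eq:chess} and Step 1, the probability is at most $Cr^{-2\beta+C\beta^2}$. A small $\beta$ gives \eqref{eq:conn}.

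\emph{Step 3: (P4).} Let $\mathcal N_Q$ be the event that the outer pairing of $Q$ has a crossing. On the torus, two interlaced outer arcs, closed up inside $Q$, have intersection number $\pm1$. So they span the homology. If this happens for two disjoint boxes, a curve of the first pair meets a curve of the second, and then some loop meets both boxes. By \eqref{eq:conn}, $\PP[\mathcal N_Q\cap\mathcal N_{Q+x}]\to0$ as $x\to\infty$. By the mean ergodic theorem, the Ces\`aro limit of these probabilities is at least $\PP[\mathcal N_Q]^2$. Hence $\PP[\mathcal N_Q]=0$.

\emph{Step 4: passing to phases.} Let $G$ be classical. Average its $2\Z^2$-translates over a block of size $R$ lying at distance $R$ from the mirror. These averages $G_R$ converge in $L^2$ to $g=\E[G\,|\,\mathcal I]$, and such functions $g$ are dense in $L^2(\mathcal I)$. By \eqref{eq:factor} and \eqref{eq:conn}, $\E[Fg]=\E[\widetilde Fg]$ for classical $F$. Thus $\langle F\rangle=\E F$ in almost every phase. In the same way,
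\[
0\le\lim_{R\to\infty}\|FG_R\|^2=\E\bigl[\,\widetilde{F\theta F}\cdot g\,\theta g\,\bigr].
\]
Take $F=1$ and $g=\mathbf1_I-\mathbf1_{\theta I}$ with $I\in\mathcal I$. Then $g\,\theta g=-g^2$, so $I=\theta I$ up to a null set. Hence almost every phase is $\theta$-invariant, and $g\,\theta g=|g|^2$ for every $g$. This gives (P1) and (P2) in almost every phase.

Finally, reflect $W_{\mathbf g}$ successively in $j$ horizontal mirrors of even height, doubling the connection each time. Call the result $W^{(j)}$. In almost every phase $|\langle W_{\mathbf g}\rangle|^{2^j}\le\langle W^{(j)}\rangle$. By Step 1, the average of the right-hand side over phases is at most $\exp(2^jC\sum d(g_t)^2)$. Letting $j\to\infty$ gives (P3). By continuity it suffices to treat countably many $F$ and $\mathbf g$. \qed

\smallskip
From now on we fix a phase with these properties. The symbols $\PP$, $\E$ and $\langle\cdot\rangle$ refer to it.

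\subsection{The two-point function}\label{sub:two}
Restrict $h$ to $2\Z^2$ and identify this lattice with $\Z^2$. By (P3) for diagonal matrices, the gradient of $h$ has a bounded spectral density. So there is a function $0\le S(p)\le C|p|^{-2}$ on $[-\pi,\pi]^2$ such that
\[
\Var\Bigl(\sum f h\Bigr)=(2\pi)^{-2}\int|\hat f|^2S\,dp\qquad\text{whenever }\sum f=0 .
\]

\begin{lemma}\label{lem:two}
The function $M(p):=|p|^2S(p)$ has a limit $\mu\ge0$ as $p\to0$.
\end{lemma}

\begin{proof}
For almost every $p_1$, let $c_j$ be the Fourier coefficients of $\omega\mapsto S(p_1,\omega)$. By reflection positivity the matrix $(c_{i+j})_{i,j\ge0}$ is non-negative. As $c_j\to0$, the $c_j$ are the moments of a positive measure on $(-1,1)$. Thus $S(p_1,\cdot)$ is a positive mixture of the functions
\begin{equation}\label{eq:poisson}
\bigl((1-\lambda)^2+4\lambda\sin^2(\omega/2)\bigr)^{-1},\qquad -1<\lambda<1 .
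\end{equation}
The same holds with the two coordinates exchanged. By (P2) it also holds along the lines $p=(\omega+q,\pm(\omega-q))$.

For $|\omega|\le1$, the logarithmic derivative of \eqref{eq:poisson} is $O(1/|\omega|)$. Near each small $p$, at least two of the four directions have $|\omega|\ge c|p|$. Hence $M$ has a version with $|\nabla M|\le C/|p|$ near the origin, and the family $M(\delta\,\cdot)$ is precompact on $\R^2\setminus\{0\}$. Next, $\sin^2(\omega/2)$ times \eqref{eq:poisson} increases on $(0,\pi)$. So $M(0,\omega)$ has a limit $\mu$ as $\omega\to0$. It remains to show that every subsequential limit $M_0$ of $M(\delta\,\cdot)$ is radial.

Stieltjes functions are closed under pointwise limits. So for $q>0$ the function $M_0(q,\omega)/(q^2+\omega^2)$ is a positive mixture of a constant and of the functions $(a^2+\omega^2)^{-1}$, $a\ge0$. Note that $|a^2+\omega^2|\ge(a^2+|\omega|^2)\cos\arg\omega$. Therefore $M_0(q,qt)$ extends holomorphically to $\re t>0$, and
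\[
|M_0(q,qt)|\le C\,\frac{|1+t^2|}{\re t}=\frac{2C}{\sin(2\re\phi)},\qquad t=\tan\phi,\quad 0<\re\phi<\frac\pi2 .
\]
For $u\in\R$ consider
\[
H(\phi):=\int_0^\infty M_0(re^{i\phi})\,e^{-(\log r-u)^2}\frac{dr}r=\int_0^\infty M_0(q,q\tan\phi)\,e^{-(\log q-\log\cos\phi-u)^2}\frac{dq}q .
\]
The imaginary part of $\log\cos\phi$ is bounded in the strip. So $H$ extends to a bounded holomorphic function on $\frac\pi{10}\le\re\phi\le\frac{4\pi}{10}$. The four mirror directions give the same conclusion for all translates of this strip by multiples of $\frac\pi4$. These translates overlap and cover $\C$, so $H$ is constant. As $u$ is arbitrary, $M_0$ is radial.
\end{proof}

We call $\mu$ the \emph{stiffness} and define the \emph{level}
\[
k:=\pi\mu/2 .
\]
Lemma~\ref{lem:two} gives the variance asymptotics in Theorem~\ref{thm:main}(i) with this real number $k\ge0$.

\section{Topological correlators}\label{sec:top}

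\subsection{Expansions in the lamination basis}
We need a version of \cite[Theorem 1.4]{BC} for the sphere. Let $\V$ be the affine variety of characters of locally unipotent representations of $\pi_1(\Sigma)$. We use the following known facts.

-- The functions $f_\Gamma$, over all laminations, form a basis of the ring of regular functions on the full character variety \cite[Theorem 12.3]{FG}. So the macroscopic ones form a basis of its quotient by the relations setting the peripheral traces to $2$. This quotient is a domain \cite[Theorem 1]{FKL}. Hence it is the coordinate ring of $\V$, and $\V$ is irreducible.

-- A product of traces of loops with total complexity $d$ is a combination of functions $f_\Gamma$ with $|\Gamma|\le d$, with coefficients at most $4^d$ in absolute value \cite[Lemma 4.8 and the proof of Theorem 4.9]{BC}.

-- The representations of minimal norm in their orbits map properly onto $\V$, see \cite{Sch}. So compact subsets of $\V$ lift to compact sets of representations, and neighbourhoods of the trivial representation $\Id$ project onto neighbourhoods in $\V$.

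A function on $\V$ is called holomorphic if it is locally the restriction of a holomorphic function on the ambient affine space.

\begin{prop}\label{prop:cauchy}
Each holomorphic function $f$ on $\V$ has a unique locally uniformly convergent expansion $f=\sum_{\Gamma\text{ macroscopic}}p_\Gamma(f)f_\Gamma$. For each $R$ there are a compact set $K\subset\V$ and a constant $C$, independent of $f$, such that
\[
\sum\nolimits_\Gamma R^{|\Gamma|}|p_\Gamma(f)|\le C\sup\nolimits_K|f| .
\]
\end{prop}

\begin{proof}
Embed $\V$ into $\C^D$ using the traces of finitely many loops. By the second fact, a monomial of degree $d$ satisfies $\sum_\Gamma R^{|\Gamma|}|p_\Gamma|\le C_R^{\,d+1}$. So the functionals $p_\Gamma$ extend to entire functions on $\C^D$, and $\sum R^{|\Gamma|}|p_\Gamma|$ is a continuous seminorm there. By continuity, it vanishes on the ideal generated by the polynomials vanishing on $\V$.

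By Cartan's Theorem B, the quotient by this ideal is the space of holomorphic functions on $\V$. By the open mapping theorem, the quotient topology is that of locally uniform convergence on $\V$. This proves the estimate. On compact sets $|f_\Gamma|\le C^{|\Gamma|}$, so the expansion passes from polynomials to their limits. It is unique because the $p_\Gamma$ are continuous.
\end{proof}

\subsection{Smooth connections and unipotent punctures}
Let $A$ be a compactly supported $\mathfrak{sl}_2(\C)$-valued one-form. Let $g_t$ be its parallel transport along the odd diagonal $e_t$ of the square $\delta t$. Put $W_A=W_{\mathbf g}$ and $Z_\delta(A)=\langle W_A\rangle$. This is an entire function of $A$. It is invariant under constant conjugations and under compactly supported gauge transformations $A\mapsto\phi^{-1}A\phi+\phi^{-1}d\phi$. By (P3),
\begin{equation}\label{eq:GD}
|Z_\delta(A)|\le e^{C\mathcal E_\delta(A)},\qquad \mathcal E_\delta(A):=\sum\nolimits_t\Bigl(\int_{e_t}|A|\Bigr)^2 .
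\end{equation}

The functional $\mathcal E_\delta^{1/2}$ is a seminorm, and $\limsup\mathcal E_\delta(A)\le C\|A\|_{L^2}^2$ for bounded piecewise continuous $A$. By Cauchy's estimates and a diagonal argument, every sequence $\delta\to0$ has a subsequence along which $Z_\delta$ converges on such forms. The limit $Z$ extends to a translation invariant entire function on $L^2$, with $|Z(A)|\le\exp(C\|A\|^2_{L^2})$.

Suppose now that $A$ is smooth outside the punctures, which are even vertices. Suppose also that in disjoint discs $|z-\lambda_i|<r_i$,
\begin{equation}\label{eq:adm}
A=X_i\cdot(\text{a scalar form}),\qquad X_i\text{ is constant and nilpotent},\qquad |A|\le\frac{M}{|z-\lambda_i|}.
\end{equation}
Fix a smooth function $\chi$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $\mathbf j\in\Z_{\ge0}^n$ put
\[
A^{\mathbf j}:=A\prod\nolimits_i\chi(2^{j_i}|z-\lambda_i|/r_i).
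\]

\begin{lemma}\label{lem:MS}
For some $c>0$, uniformly in $\delta$ and $\mathbf j$,
\[
|Z_\delta(A)-Z_\delta(A^{\mathbf j})|\le C_{M,n}\,e^{C\mathcal E_\delta(A^{\mathbf0})}\,2^{-c\min_ij_i}.
\]
\end{lemma}

\begin{proof}
Odd diagonals stay at distance at least $\delta/\sqrt2$ from the punctures. So $Z_\delta(A^{\mathbf j})=Z_\delta(A)$ when all $j_i$ are large. By telescoping, it suffices to bound the mixed backward difference of $Z_\delta(A^{\mathbf j})$, taken in all indices with $j_i\ge1$, by $C_{M,n}e^{C\mathcal E_\delta(A^{\mathbf0})}2^{-c\sum j_i}$.

For these indices, interpolate affinely between the cutoffs at levels $j_i-1$ and $j_i$, with a complex parameter $s_i$. Choose a Hermitian matrix $H_i$ of norm one with $[H_i,X_i]=2X_i$. Apply the gauge transformation $\phi=\exp(-f_iH_i/2)$, where
\[
f_i:=\beta\log\max\bigl(|z-\lambda_i|/r_i,\,2^{-j_i}\bigr)
\]
in the $i$th disc and $f_i=0$ outside. It multiplies $X_i$ by $e^{f_i}$ and adds a term of size at most $\beta/|z-\lambda_i|$ on $j_i$ dyadic annuli.

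The part of the form containing $s_i$ is supported on two dyadic annuli where $e^{f_i}\le C2^{-\beta j_i}$. So for $|s_i|\le2^{\beta j_i}$ the energy of the new form is at most $C\mathcal E_\delta(A^{\mathbf0})+C_{M,n,\beta}+C\beta^2\sum j_i$. Use \eqref{eq:GD} and the Schwarz lemma in each $s_i$. The mixed difference is at most
\[
C_{M,n,\beta}\,e^{C\mathcal E_\delta(A^{\mathbf0})}\,2^{(C\beta^2-\beta)\sum j_i}.
\]
It remains to fix a small $\beta>0$.
\end{proof}

Each locally unipotent $\rho$ is the holonomy of a compactly supported flat form $A_\rho$ satisfying \eqref{eq:adm}. To construct it, draw disjoint cuts from the punctures to a common point. Spread the nilpotent logarithm of each local monodromy across the corresponding cut, over a sector near the puncture. Around the common point the form is a pure gauge, and it extends flatly inside because $\SL$ is simply connected. The bounds on $A_\rho$ are uniform for $\rho$ in compact sets, and $A_\rho$ can be taken small when $\rho$ is close to $\Id$. When the punctures move, we transport $A_\rho$ by a diffeomorphism.

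By (P4), the loops meeting a large box can be closed up outside it without crossings. So the lamination in \eqref{eq:tau} is well defined, the sum there is finite, and $\tau^\delta(\rho)=Z_\delta(A_\rho)$. Lemma~\ref{lem:MS} and Montel's theorem give the following.

\begin{cor}\label{cor:tau}
Along a sequence on which $Z_\delta\to Z$, the correlators $\tau^\delta$ converge locally uniformly on $\V$ to $\tau(\rho)=\lim_{\mathbf j\to\infty}Z(A_\rho^{\mathbf j})$. The function $\tau$ is holomorphic on $\V$, continuous in the punctures, and has non-negative coefficients $p_\Gamma(\tau)$.
\end{cor}

\subsection{The whole-plane tau-function}
The Riemann--Hilbert problem for $(\lambda,\rho)$ asks for a matrix function $Y$ with monodromy $\rho$ and $Y(\infty)=\Id$, such that $Y'Y^{-1}=\sum_iJ_i/(z-\lambda_i)$ with nilpotent $J_i$. For fixed punctures, it is solvable outside a closed analytic set of representations that does not contain $\Id$, see \cite{Mal}. The Jimbo--Miwa--Ueno form is
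\[
\varpi=\sum\nolimits_{i<j}\Tr(J_iJ_j)\,d\log(\lambda_i-\lambda_j).
\]
Let $\widetilde\varpi$ be the same form for the mirror image of $(\lambda,\rho)$. Let $\tau^\star$ be the series \eqref{eq:tau} for $\Theta^\star$.

\begin{lemma}\label{lem:star}
As $R\to\infty$, the functions $\tau_{\mathbb H}(\lambda+iR;\cdot)$ converge to $\tau^\star$ locally uniformly on $\V$. Moreover, $d_\lambda\tau^\star=(\varpi+\widetilde\varpi)\tau^\star$ wherever both Riemann--Hilbert problems are solvable.
\end{lemma}

\begin{proof}
Suppose that both problems are solvable, with residues $J_i$ and $\widetilde J_i$. Use their solutions in the discs of radius $R/2$ around $\pm iR$, and the identity matrix outside. The jumps on the two circles are $\Id+O(1/R)$. So the problem with $2n$ punctures is solvable for large $R$, and its residues are $J_i+O(1/R)$ and $\widetilde J_i+O(1/R)$. This holds locally uniformly in $(\lambda,\rho)$.

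Since $\sum J_i=0$, the terms of the Jimbo--Miwa--Ueno form that couple the two clusters give $\partial_R\tau_{\mathbb H}=O(R^{-2})\tau_{\mathbb H}$. Hence $\tau_{\mathbb H}(\lambda+iR;\rho)$ converges, and the limit satisfies the stated equation. By the maximum principle, locally uniform convergence extends across proper analytic subsets. So it holds on the irreducible characters, and then on all of $\V$.

By Theorem~\ref{thm:known} and Proposition~\ref{prop:cauchy}, the coefficients of the limit are the limits of the coefficients for the CLE(4) in $\mathbb H-iR$. These ensembles converge to $\Theta^\star$ \cite[Appendix A]{MWW}, so the limit is $\tau^\star$.
\end{proof}

\subsection{Double-dimers as a reference model}\label{sub:dd}
Consider the dimer lattice of Example~\ref{ex}(iii), with the constant edge weight $\epsilon=1/\sqrt2$. For one cover, record which midpoints are matched inside a given square. The empty set has weight $1$, an adjacent pair has weight $\epsilon$, and the full set has weight $2\epsilon^2=1$. These weights are invariant under taking complements.

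Colour the squares as a chessboard. For two covers, label a side by the number of covers in which its midpoint is matched inside the adjacent black square. Only the label $1$ carries a marked point. The invariance under complements shows that black and white squares carry the same weights, so we obtain a tile model. Its loops are the double-dimer loops, apart from those contained in one square.

The gate of one cover is the six-vertex gate $(\epsilon)\oplus\left(\begin{smallmatrix}1&\epsilon\\ \epsilon&1\end{smallmatrix}\right)\oplus(\epsilon)$, and $B$ is its tensor square. So the model is positive. The interaction in Example~\ref{ex}(iii) multiplies $B$ on both sides by a positive diagonal matrix, which preserves positivity.

On the torus, a shading exists when the two covers have the same homology class modulo $2$. This event has probability at least $\frac14$. So any limit is translation invariant and absolutely continuous with respect to the product of two copies of the mixing dimer measure of maximal entropy. Hence it equals this product, and almost every phase projects onto it. All loops are finite, and one cover has height variance $(\pi^{-2}+o(1))\log|x|$, see \cite[Section 4]{KOS}. Thus $k=1$ for double-dimers. We mark the objects related to this model by the index $\dd$.

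\begin{lemma}\label{lem:dd}
Every subsequential limit $\tau_\dd$ equals $\tau^\star$.
\end{lemma}

\begin{proof}
The law of $\Theta^\star$ is rotation invariant, so we may use the axes of the dimer lattice. Join the punctures by cuts made of finitely many axis-parallel segments. Kenyon's identity \cite{Ken,Dub} gives
\[
\tau^\delta_\dd(\rho)=\det(1+S_\rho K^{-1}),\qquad \tau^\delta_{\mathbb H-iR}(\rho)=\det\bigl(1+S_\rho(K^{-1}+E)\bigr).
\]
It passes from finite domains to the plane and the half-plane because all loops are finite. The matrices are indexed by the $O(1/\delta)$ vertices adjacent to the cuts, and $\|S_\rho\|\to0$ as $\rho\to\Id$.

On each pair of parity classes, $K^{-1}(b,w)$ is a linear combination of $\delta/(b-w)$ and its conjugate, up to $O(\delta^2/|b-w|^2)$. The term $E(b,w)$ is, up to sign, $K^{-1}$ evaluated with $b$ reflected in the boundary; see \cite[Section 2]{BI}. Hilbert's inequalities for the kernels $1/(i-j)$ and $1/(i+j)$ show that $\|K^{-1}\|\le C$ on the cuts, uniformly in $\delta$.

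The main term of $E$ expands into a geometric series of rank one kernels, with total trace norm $O(1/R)$. The remainder has entries $O(\delta^2)$, so its trace norm is $O(\delta^{1/2})$. Thus, for $\rho$ close to $\Id$, the ratio of the two determinants is $1+O(1/R)+O(\delta^{1/2})$. Let $\delta\to0$ and then $R\to\infty$. Theorem~\ref{thm:known} and Lemma~\ref{lem:star} give $\tau_\dd=\tau^\star$ near $\Id$, hence on all of $\V$.
\end{proof}

\section{The limit is a power of the tau-function}\label{sec:cur}

Fix a sequence $\delta\to0$ along which $Z_\delta\to Z$ for our phase and $Z_{\dd,\delta}\to Z_\dd$ for double-dimers. We may also assume that $\log_2\delta$ converges modulo $1$. The goal of this section is the following.

\begin{prop}\label{prop:power}
As Taylor series at $A=0$, one has $\log Z=k\log Z_\dd$. Consequently, $\tau=(\tau^\star)^k$ near the trivial character.
\end{prop}

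Let $G_n$ and $G_n^c$ be the $n$th derivatives at zero of $Z$ and of $\log Z$. They are bounded symmetric multilinear forms on $L^2$. For a scalar form $a$ we have $Z_\delta(a\sigma)=\E e^{h(da)}$, where $h$ is extended as a constant to the diamond around each even vertex. The two cosets of $2\Z^2$ formed by the even vertices give the same limit, by (P3). So Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:G2}
G_2(a\sigma,b\sigma)=\mu\,(da,(-\Delta)^{-1}db).
\end{equation}
By invariance under conjugations, $G_1=0$ and \eqref{eq:G2} determines $G_2$.

We write $G_n(A_1,\dots,A_n)=\int u\wedge A_1\wedge\dots\wedge A_n$. The kernel $u$ is a distribution and a one-form in each variable $z_i=x_i+iy_i$. Let $U_x$ be the set of configurations with distinct $x_i$, and $U_y$ the set of those with distinct $y_i$.

\subsection{Harmonicity}

\begin{lemma}\label{lem:harm}
On $U_x\cup U_y$, the kernels of $G_n$ and $G_n^c$ are closed and co-closed in each variable.
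\end{lemma}

\begin{proof}
It suffices to treat $G_n$ on $U_y$. Closedness follows from gauge invariance. By linearity and unitary conjugation, co-closedness means that $G_n$ vanishes when one argument is $\mathsf N=\sigma\,{*d\varphi}$, with $\varphi$ real.

By (P1), the kernel $Z(A+\theta A')$ is positive semidefinite on forms supported on one side of a horizontal or vertical mirror. Here $\theta A'$ is minus the Hermitian conjugate of the pullback of $A'$. So the Cauchy--Schwarz inequality holds for the forms $G_n$. By (P2) it also holds for diagonal mirrors, if all arguments are multiples of $\sigma$. By \eqref{eq:G2}, $\|\mathsf N\|^2$ is a multiple of $\int\nabla\varphi\cdot\nabla(\varphi\circ\theta)$. Thus $\|\mathsf N\|=0$ for every mirror avoiding the support of $\varphi$.

We prove the following by induction on $j$. Suppose that $A_1,\dots,A_{j-1},\mathsf N$ are supported in disjoint horizontal strips, listed from the top. Suppose that all the other arguments, which may overlap, lie below these strips. Then $G_n$ vanishes.

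Put a mirror between $\mathsf N$ and the other arguments. It suffices to show that
\begin{equation}\label{eq:null}
G_{2j}(A_1,\dots,A_{j-1},\mathsf N,\theta\mathsf N,\theta A_{j-1},\dots,\theta A_1)=0 .
\end{equation}
For $j=1$ this was just noted. By a partition of unity, we may assume that the support of $\varphi$ is small compared with its distance to the mirror.

Fix $\mathsf N$ and view \eqref{eq:null} as a distribution in the other $2j-2$ points. These range over a convex set: $j-1$ ordered points above $\mathsf N$, and $j-1$ ordered points below $\theta\mathsf N$. By the induction hypothesis and its mirror image, the distribution is harmonic in each variable. So it is real-analytic, and it is enough to show that it vanishes when all these points are far to the right.

In that case a vertical mirror separates $\mathsf N$ and $\theta\mathsf N$ from the other arguments. The squared norm of this pair is a value of $G_4$ on four forms of the type $\sigma\,{*d\varphi}$, located at the corners of a rectangle. A diagonal mirror separates one corner from the other three. So this value is zero.
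\end{proof}

\subsection{The stiffness is not affected by distant insertions}
Let $a_{\varepsilon,\eta}=|R|^{-1/2}\mathbf1_R\,dx$, where $R=[-\varepsilon,\varepsilon]\times[-\eta\varepsilon,\eta\varepsilon]$. Below, $\eta$ runs over negative powers of two, and $\varepsilon$ runs over the positive limits of the numbers $2^i\delta$.

\begin{lemma}\label{lem:schw}
Let $n\ge3$, and let $A_3,\dots,A_n$ be smooth and compactly supported in the quadrant $x,y>0$. Then
\begin{equation}\label{eq:schw}
\lim_{\eta\to0}\limsup_{\varepsilon\to0}\bigl|G_n^c(a_{\varepsilon,\eta}\sigma,\,a_{\varepsilon,\eta}\sigma,\,A_3,\dots,A_n)\bigr|=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be a linear combination of $A_3,\dots,A_n$ with bounded coefficients, and put $F=W_A$. For even integers $r,s$, let $X_{r,s}=h(d(\mathbf1_Rdx))$, where $R=[-r,r]\times[-s,s]$ in lattice units. Up to sign, this is twice the trapezoidal sum of $h(x,s)-h(x,-s)$ over even $x\in[-r,r]$. Put
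\[
v_F(r,s):=\langle FX_{r,s}^2\rangle/(4rs).
\]
By Lemma~\ref{lem:two} and the boundedness of $M$,
\begin{equation}\label{eq:v}
v_1(r,s)\to\mu\qquad\text{as }s\to\infty\text{ and }r/s\to\infty .
\end{equation}
Assume that $r\delta$ and $s\delta$ are small. By \eqref{eq:GD} and Cauchy's estimates, $v_F$ is bounded. For the same reason, it changes by $O(l\delta)$ when $F$ is translated by $l$ lattice steps.

Let $X^+$ be the translate of $X_{r,s}$ by $s$ steps upwards, and let $\theta$ be the reflection in the horizontal axis. Then $X_{r,2s}=X^+-\theta X^+$, so
\begin{equation}\label{eq:double}
v_F(r,s)-v_F(r,2s)=\langle FX^+\cdot\theta X^+\rangle/(4rs)+O(s\delta).
\end{equation}
We sum this over a dyadic range $s_0\le s<s_1$ in three ways. For $F=1$ there is no error term, and we get $\sum\|X^+\|^2/(4rs)=v_1(r,s_0)-v_1(r,s_1)$. With $F\,\theta F$ in place of $F$, we get $\sum\|FX^+\|^2/(4rs)\le C$. For $F$ itself, the Cauchy--Schwarz inequality now yields
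\[
|v_F(r,s_1)-v_F(r,s_0)|\le C\,|v_1(r,s_1)-v_1(r,s_0)|^{1/2}+O(s_1\delta).
\]
The same bound holds for doubling $r$. In that case one uses the vertical axis, and the cross term in \eqref{eq:double} has the opposite sign.

Fix a large power of two $\ell$. Starting from $(\ell/\eta,\ell)$, double $r$ until $r\delta\to\varepsilon$, and then double $s$ until $s=\eta r$. Along this path $s\ge\ell$ and $r/s\ge1/\eta$. By \eqref{eq:v}, the total changes of $v_F$ and $v_1$ are $o(1)+O(\varepsilon)$, where $o(1)$ refers to $\ell\to\infty$ and $\eta\to0$.

At the starting point the rectangle has a fixed lattice size. Up to an error $O(K\delta)$, we may replace $X^2$ by its average $Y$ over $K\times K$ translates. A mirror between $Y$ and $F$ gives
\[
|\langle F(Y-\E Y)\rangle|\le C\,\|Y-\E Y\|_{L^2}.
\]
By ergodicity this tends to zero as $K\to\infty$. So $v_F-\langle F\rangle v_1\to0$ at the starting point as $\delta\to0$.

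Writing $a=a_{\varepsilon,\eta}\sigma$, we conclude that $Z''(A)[a,a]-Z(A)G_2(a,a)$ tends to zero in the sense of \eqref{eq:schw}, uniformly in $A$. Also $Z'(A)[a]\to0$ boundedly as $\varepsilon\to0$, since $a\to0$ weakly in $L^2$. Hence $(\log Z)''(A)[a,a]-G_2(a,a)$ tends to zero for small $A$. Cauchy's formula in the coefficients of $A$ gives \eqref{eq:schw}.
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:liou}
Let $n\ge3$. Let $D$ be a bounded symmetric $n$-linear form on $L^2$, invariant under translations and conjugations. Assume that $D$ vanishes when an argument is exact, that its kernel is co-closed on $U_x\cup U_y$, and that it satisfies \eqref{eq:schw}. Then $D=0$. The same is true for forms defined only on multiples of $\sigma$.
\end{lemma}

\begin{proof}
Fix the Lie algebra elements in all arguments, so that the kernel $u$ is scalar.

\emph{Step 1: $D$ is determined by its kernel on $U_y$.} The form $D$ is a bounded multilinear function of $dA_1,\dots,dA_n\in\dot H^{-1}(\R^2)$. For $f\in C_c^\infty(\R)$, the measure $f'(x)\delta_{y_0}(y)$ lies in $\dot H^{-1}$ and depends continuously on $y_0$. So the value of $D$ on $n$ such measures is a continuous function of their heights. It is therefore determined by its values at distinct heights. These measures span a dense subspace, which proves the claim.

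\emph{Step 2: the poles.} On $U_x\cup U_y$, the $dz_i$-components of $u$ are holomorphic in $z_i$, and the $d\bar z_i$-components are antiholomorphic. Suppose that the discs of radii $r_i$ around the points $z_i$ have disjoint projections to one of the axes. The mean value property and boundedness on $L^2$ then give
\begin{equation}\label{eq:point}
|u(z_1,\dots,z_n)|\le C\,(r_1\cdots r_n)^{-1}.
\end{equation}

Fix $z_2,\dots,z_n$ with distinct abscissas and distinct ordinates. Consider a component of $u$ containing $dz_1$; the case of $d\bar z_1$ is symmetric. It is holomorphic in $z_1$ outside the finitely many points $p=x_j+iy_l$, $j,l\ge2$. By \eqref{eq:point}, it has poles of order at most two at these points and is $O(1/|z_1|)$ at infinity.

This component is annihilated by one of the operators $\partial_{z_j}$, $\partial_{\bar z_j}$. Apply this operator to the Laurent expansion at $p$. The term of highest order shows that there is no pole unless the operator annihilates $p$ as well. So poles occur only at $p=z_j$, and only in components containing $dz_1dz_j$. The period of $u$ in $z_1$ around $z_j$ vanishes, because $D$ vanishes on exact forms. So the residue is zero.

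By symmetry we may take $j=2$. The singular part of $u$ at $z_1=z_2$ is thus
\begin{equation}\label{eq:ope}
b\,\frac{dz_1dz_2}{(z_1-z_2)^2}+b'\,\frac{d\bar z_1d\bar z_2}{(\bar z_1-\bar z_2)^2},
\end{equation}
where $b$ and $b'$ are functions of $z_2,\dots,z_n$. They are limits of components of $u$ multiplied by the corresponding squares, as $z_1\to z_2$ either vertically or horizontally. By \eqref{eq:point} and Vitali's theorem, they extend real-analytically to the set $U_x\cup U_y$ for $n-1$ points. This set is connected, since every component of $U_x$ meets every component of $U_y$.

\emph{Step 3: $b=b'=0$.} By the symmetry of $D$, these coefficients are symmetric in the first two Lie algebra elements. By polarization and conjugation, we may take both elements equal to $\sigma$. By analyticity and translation invariance, we may take $z_2=0$ and let the other points be generic points of the positive quadrant. Integrate these points against test forms with small supports. This gives a bounded bilinear form on $\dot H^{-1}$. Near the origin its kernel is \eqref{eq:ope} plus a bounded term.

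Dilate about the origin along the values of $\varepsilon$ in \eqref{eq:schw}. Dilations are isometries of the space of $L^2$ one-forms, so there is a weak subsequential limit $D_0$. Off the diagonal, its kernel is \eqref{eq:ope} with constant $b$ and $b'$.

The scalar product of $\dot H^{-1}$ has a kernel of this form with equal non-zero coefficients. Subtract a multiple of it to cancel $b'$. On two measures as in Step 1, the remaining form equals, up to sign,
\[
(b-b')\iint\frac{f_1(x_1)f_2(x_2)}{(z_1-z_2)^2}\,dx_1dx_2 .
\]
This integral jumps at $y_1=y_2$ by a non-zero multiple of $\int f_1'f_2$. Continuity forces $b=b'$. By Step 1, $D_0$ is then a fixed non-zero multiple of $b$ times the scalar product. Since $\|da_{1,\eta}\|_{\dot H^{-1}}\to1$ as $\eta\to0$, condition \eqref{eq:schw} gives $b=0$.

Hence each component of $u$ is entire in $z_1$ or $\bar z_1$ and vanishes at infinity. So $u=0$ at generic points, and by continuity on all of $U_y$. Step 1 gives $D=0$.
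\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:power}]
Put $D_n=G_n^c-kG^c_{\dd,n}$. By \eqref{eq:G2} and the definition of $k$, we have $D_1=D_2=0$. Gauge invariance reads
\[
(\log Z)'(A)\bigl[\,d\varphi+[A,\varphi]\,\bigr]=0 .
\]
It expresses $G_n^c(d\varphi,\dots)$ linearly through $G_{n-1}^c$, by the same formula for both models. So if $D_{n-1}=0$, then $D_n$ vanishes on exact forms. Lemmas~\ref{lem:harm}, \ref{lem:schw} and~\ref{lem:liou} then give $D_n=0$. This proves the identity of Taylor series.

For $\rho$ close to $\Id$, Lemma~\ref{lem:MS} applies to $\zeta A_\rho$ with fixed constants, for all $\zeta$ in a large disc. Hence $Z(\zeta A_\rho^{\mathbf j})$ and $Z_\dd(\zeta A_\rho^{\mathbf j})$ are within $\frac12$ of $1$ for $|\zeta|\le2$, uniformly in $\mathbf j$. Evaluate the identity at $\zeta=1$ and let $\mathbf j\to\infty$. Corollary~\ref{cor:tau} and Lemma~\ref{lem:dd} give $\tau=(\tau^\star)^k$.
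\end{proof}

\section{Proof of the main results}\label{sec:main}

It remains to show that $k\in\{0,1\}$. In the first three subsections we assume that $k>0$ and take $n=4$. The punctures are the images of $0,t,1,\infty$ under a fixed M\"obius map sending $-1$ to $\infty$. The parameter $t$ ranges over the universal cover of a small punctured disc, and we write $\tau_t$ and $\tau_t^\star$. The \emph{core} is the loop around $0$ and $t$. Its trace is denoted by $2\cos\pi\alpha$. Replacing $t$ by $te^{2\pi i}$ amounts to a Dehn twist along the core.

\subsection{Laminations on the four-punctured sphere}\label{sub:four}
Macroscopic simple loops are indexed by slopes in $\mathbb Q\cup\{\infty\}$, the core having slope $\infty$. For $m\ge1$ and $l\in\Z$, let $\Gamma_{m,l}$ consist of $d=\gcd(m,l)$ loops of slope $l/m$. For $l\ge0$, let $\Gamma_{0,l}$ consist of $l$ copies of the core. These are all the macroscopic laminations, and $|\Gamma_{m,l}|\asymp m+|l|$. We write $f_{m,l}$ for their trace functions. The half twist along the core sends $l$ to $l+m$.

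Write the trace of the loop of slope $r$ as $2-\xi_r^2$. With a suitable choice of signs, the classical Fricke relations say that $(\xi_r)$ is a Markoff map in the sense of \cite{Bow}:
\[
\xi_\infty^2+\xi_0^2+\xi_1^2=\xi_\infty\xi_0\xi_1,\qquad \xi_r+\xi_{r'}=\xi_s\xi_{s'} .
\]
The second relation holds for adjacent Farey triangles $(r,s,s')$ and $(r',s,s')$. For $\alpha\notin1+2\Z$ and $y\in\C^*$, a solution is given by
\[
\xi_\infty=u+u^{-1},\qquad \xi_j=y^{1/2}u^j+\frac{\xi_\infty^2}{\xi_\infty^2-4}\,y^{-1/2}u^{-j}\quad(j\in\Z),\qquad u=ie^{i\pi\alpha/2}.
\]
The map $(\alpha,y)\mapsto\V$ is holomorphic and generically a local isomorphism. The half twist acts by $y\mapsto u^2y$. Induction along the Farey tree gives the following two statements.

\smallskip\noindent (E) On the line $\alpha=0$ we have $\xi_j=i^jy^{1/2}$. For $m\ge1$, the function $f_{m,l}$ is a polynomial in $y$ of degree $m$ with leading coefficient $(-1)^{d+l}$. This equals $1$ if $m$ is even.

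\smallskip\noindent (O) On the line $\xi_\infty=2$, $\xi_j=i(x+2j)$, we have $\alpha=1$. For $m\ge1$, the function $f_{m,l}$ is a polynomial in $x$ of degree $2m$ with leading coefficient $(-1)^{d+m}$. This equals $1$ if $m$ is odd.

\smallskip
On the second line the half twist acts by $x\mapsto x+2$. Reducing $l$ modulo $m$, we obtain
\begin{equation}\label{eq:poly}
|f_{m,l}|\le C_m(1+|l|)^{2m},\qquad m\ge1 .
\end{equation}
This holds on compact subsets of the two lines, and at each point $(\alpha,y)$ with real $\alpha$.

\subsection{Asymptotics of the tau-function}
The next lemma is a variant of Jimbo's formula \cite{Jim}. We include a proof because the local monodromies are unipotent.

\begin{lemma}\label{lem:jimbo}
Let $0<\re\alpha<1$. There are constants $c$, $b\ne0$ and $\tilde b$, depending on $\rho$, such that as $t\to0$ with bounded argument,
\[
\tau^\star_t(\rho)=c\,|t|^{\alpha^2/2}\bigl(1+b\,t^{1-\alpha}+\tilde b\,\bar t^{\,1-\alpha}+o(|t|^{1-\re\alpha})\bigr).
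\]
\end{lemma}

\begin{proof}
The form $\varpi$ is M\"obius invariant, because $\sum_{j\ne i}\Tr J_iJ_j=-\Tr J_i^2=0$. So we compute it for the punctures $0,t,1,\infty$.

Put $\Lambda=\alpha\sigma/2$. It is the sum of the two nilpotent matrices $\frac12\Lambda\pm\frac\alpha4(E_{12}-E_{21})$. Let $Y_{\rm in}(z)=(\Id+O(1/z))z^\Lambda$ solve the Fuchsian system with these residues at $0$ and $1$. Let $Y_{\rm out}(z)=(\Id+O(z))z^\Lambda$ solve the system with the opposite residues at $1$ and $\infty$, and with residue $\Lambda$ at $0$.

A pair of unipotent matrices with product $e^{\pm2\pi i\Lambda}$ is irreducible. So it is unique up to a diagonal conjugation. After two such conjugations, $Y_{\rm in}$ and $Y_{\rm out}$ realize the restrictions of $\rho$ to the two sides of the core. The off-diagonal entries of the four nilpotent residues remain non-zero.

Use $t^{\Lambda/2}Y_{\rm in}(z/t)$ inside the circle $|z|=|t|^{1/2}$, and $t^{-\Lambda/2}Y_{\rm out}(z)$ outside it. Near the circle their ratio is $\Id+O(|t|^{(1-\re\alpha)/2})$. So for small $t$ the Riemann--Hilbert problem is solvable, and its solution is $\Id+o(1)$ times this approximation. It follows that
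\[
J_0+J_t=\Lambda+o(1),\qquad J_t=t^{-\alpha/2}(b_1E_{21}+o(1)),\qquad J_1=t^{-\alpha/2}(b_2E_{12}+o(1)),
\]
with $b_1b_2\ne0$.

We have $\varpi=\varsigma\,dt/(t(t-1))$, where $\varsigma=(t-1)\Tr J_0J_t+t\Tr J_1J_t$. By the asymptotics above, $\varsigma\to-\alpha^2/4$. The Schlesinger equations give
\[
\varsigma'=\Tr J_0J_t+\Tr J_1J_t=b_1b_2\,t^{-\alpha}(1+o(1)).
\]
Hence
\[
\varpi=\Bigl(\frac{\alpha^2}{4t}-\frac{b_1b_2}{1-\alpha}\,t^{-\alpha}(1+o(1))\Bigr)dt .
\]
The same computation applies to $\widetilde\varpi$, with $\bar t$ in place of $t$. Now integrate the equation of Lemma~\ref{lem:star}.
\end{proof}

The variety $\V$ is irreducible. So by Proposition~\ref{prop:power} and analytic continuation, $\tau_t(\rho)$ is one of the values of $\tau_t^\star(\rho)^k$ whenever $\tau_t^\star(\rho)\ne0$. By continuity in $t$, the branch is fixed as $t\to0$. If $c\ne0$, this gives
\begin{equation}\label{eq:asym}
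\tau_t(\rho)=c'\,|t|^{k\alpha^2/2}\bigl(1+kb\,t^{1-\alpha}+k\tilde b\,\bar t^{\,1-\alpha}+o(|t|^{1-\re\alpha})\bigr),\qquad c'\ne0 .
\end{equation}
The condition $c\ne0$ holds outside a countable union of complex curves, namely the zero sets of the functions $\tau^\star_{e^{-L}}$ with integer $L$.

For large integers $L$, let $\tau_{L,j}$ be the function $\tau_t$ at $t=e^{-L+2\pi ij}$. Put
\[
\psi_L:=\frac1L\log\bigl(|\tau_{L,1}-\tau_{L,0}|+|\tau_{L,2}-\tau_{L,1}|\bigr),\qquad \Phi:=\re\bigl(\tfrac12k\alpha^2+1-\alpha\bigr).
\]
In $\Phi$ we choose $\alpha$ with $0\le\re\alpha\le1$; then $\Phi$ is a continuous function on $\V$. For $0<\re\alpha<1$ and $\alpha\ne\frac12$, the three numbers $be^{-2\pi ij\alpha}+\tilde be^{2\pi ij\alpha}$, $j=0,1,2$, are not all equal. So \eqref{eq:asym} gives
\begin{equation}\label{eq:rates}
\psi_L\to-\Phi,\qquad L^{-1}\log|\tau_{L,0}|\to-\tfrac12k\re\alpha^2
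\end{equation}
at all such points outside the exceptional curves. In particular, \eqref{eq:rates} holds almost everywhere.

We also need a crude uniform bound. On compact subsets of $\V$,
\begin{equation}\label{eq:crude}
|\tau_{L,j}|\le e^{CL},\qquad 0\le j\le L .
\end{equation}
To see this, start from the form $A_\rho$ for a fixed value $t_0$. Pull it back by a diffeomorphism that is the identity outside a fixed disc, is $z\mapsto zt_0/t$ on a disc of radius $2|t|$, and is uniformly Lipschitz in the coordinate $\log z$ between them. The new form satisfies \eqref{eq:adm} with a fixed $M$, in discs of radius of order $|t|$ around $0$ and $t$. It is $O(1/|z|)$ in the long annulus, so $\|A^{\mathbf0}\|_{L^2}^2\le CL$. Now \eqref{eq:crude} follows from \eqref{eq:GD} and Lemma~\ref{lem:MS}.

Thus the functions on the left-hand sides in \eqref{eq:rates} are plurisubharmonic and locally uniformly bounded from above.

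\subsection{The level equals one}

\begin{prop}\label{prop:level}
If $k>0$, then $k=1$.
\end{prop}

\begin{proof}
\emph{Step 1: $k\ge1$.} Use the coordinates $(\alpha,y)$ near a point with $\re\alpha=1$ and $\alpha\ne1$. Put $\beta=\alpha-1$. The values $\beta$ and $-\beta$ give the same trace, so on both sides of the line $\re\beta=0$ we have
\[
-\Phi=-\tfrac12k\re(1+\beta^2)+(k-1)\,|\re\beta| .
\]
Apply Fatou's lemma to the sub-mean value inequality for $\psi_L$. By \eqref{eq:rates}, the function $-\Phi$ satisfies this inequality at almost every centre, hence at every centre by continuity. Its first term is harmonic. So $k\ge1$.

\emph{Step 2: truncation of the series.} Let $p_{m,l}\ge0$ be the coefficients of $\tau_{L,0}$. The coefficients of $\tau_{L,L}$ are the same numbers, with $l$ shifted by $\pm2mL$. Apply Proposition~\ref{prop:cauchy} and \eqref{eq:crude} to both functions. Since $\max(|l|,|l\pm2mL|)\ge\frac12(|l|+mL)$, for every $R$ there is $C$ such that
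\[
p_{m,l}\le e^{CL}R^{-|l|-mL}.
\]
Hence for any compact subset of $\V$ there is $M$, independent of $L$, such that the terms with $m>M$ or $|l|>ML$ contribute $O(e^{-2L})$ to $\tau_{L,0}$ on this subset. For the remaining terms with $m\ge1$, the bound \eqref{eq:poly} is polynomial in $L$.

\emph{Step 3: crossings are rare.} Put $P_m=\sum_lp_{m,l}$ and $\kappa=\min(1,k/2)$. We claim that
\begin{equation}\label{eq:Pm}
P_m\le e^{-\kappa L+o(L)},\qquad 1\le m\le M .
\end{equation}
By Hartogs' lemma, the upper bounds contained in \eqref{eq:rates} hold locally uniformly near the two lines of Section~\ref{sub:four}, away from the trivial character. On the line (O) this gives
\[
\sup\nolimits_{|x|=1}|\tau_{L,0}|\le e^{-kL/2+o(L)} .
\]
Near the line (E) we have $\Phi=1+O(|\alpha|)$ and $\tau_{L,1}(\alpha,y)=\tau_{L,0}(\alpha,e^{\pm2\pi i\alpha}y)$. Apply Cauchy's estimate to the $\alpha$-derivative of $\tau_{L,1}-\tau_{L,0}$ at $\alpha=0$, on arbitrarily small discs. This gives
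\[
\sup\nolimits_{|y|=1}|\partial_y\tau_{L,0}(0,y)|\le e^{-L+o(L)} .
\]

We prove \eqref{eq:Pm} by downward induction on $m$. For even $m$, take the coefficient of $y^m$ in $\tau_{L,0}$ on the line (E). For odd $m$, take the coefficient of $x^{2m}$ on the line (O). In both cases the coefficient is at most $e^{-\kappa L+o(L)}$ in absolute value.

Laminations $\Gamma_{m',l}$ with $m'<m$ do not contribute to it. Those with $m'=m$ contribute exactly $P_m$, by (E) and (O). Since $p_{m',l}\ge0$, those with $m'>m$ contribute at most
\[
L^C\sum\nolimits_{m<m'\le M}P_{m'}+O(e^{-2L})
\]
in absolute value. This proves \eqref{eq:Pm}.

\emph{Step 4: conclusion.} For all real $\alpha\in(0,1)$ outside a countable set, there is $y$ such that \eqref{eq:rates} holds at $(\alpha,y)$. The terms with $m=0$ cancel in $\psi_L$. So Step 2, \eqref{eq:poly} and \eqref{eq:Pm} give $\psi_L\le-\kappa+o(1)$ at this point. By continuity,
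\[
\tfrac12k\alpha^2+1-\alpha\ \ge\ \min(1,k/2)\qquad\text{for all }\alpha\in[0,1].
\]
At $\alpha=1/k$ the left-hand side equals $1-1/(2k)$. This is less than $1$, and it is less than $k/2$ unless $k=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The level $k$ was defined in Section~\ref{sub:two} without passing to a subsequence of meshes. By Proposition~\ref{prop:level}, it equals $0$ or $1$.

(i) The variance asymptotics follows from Lemma~\ref{lem:two}. On multiples of $\sigma$, the forms $G_n^c$ vanish on exact arguments. By Lemmas~\ref{lem:harm}, \ref{lem:schw} and~\ref{lem:liou}, they vanish identically for $n\ge3$. With \eqref{eq:G2}, every subsequential limit of $\E e^{h(da)}$ equals $\exp\bigl(\frac\mu2(da,(-\Delta)^{-1}da)\bigr)$, where $\mu=2k/\pi$. Every smooth compactly supported function of mean zero has the form $da$ with $a$ compactly supported. This proves (i).

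(ii) By Corollary~\ref{cor:tau}, every sequence of meshes has a subsequence along which $\tau^\delta$ converges locally uniformly on $\V$. By Proposition~\ref{prop:power} and the irreducibility of $\V$, the limit is $1$ if $k=0$ and $\tau^\star$ if $k=1$. So $\tau^\delta$ converges to this function as $\delta\to0$. Apply Proposition~\ref{prop:cauchy} to the difference. Since $\#\mathrm{loops}(\Gamma)\le|\Gamma|$, the expansion \eqref{eq:tau} gives (ii). \qed

\end{document}
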